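\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cer}{\operatorname{cer}}
\newcommand{\tA}{\widetilde{A}}

\title{Unitaries in a Simple $C^*$-algebra of Stable Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $A$ be a simple \CA\ of stable rank one and let $u$ be a unitary in the identity component of the unitary group of $\tA$. We prove that for every $\ep>0$ there is a selfadjoint $h\in\tA$ with
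$$
\|u-\exp(ih)\|<\ep .
$$
No assumption is made on comparison, traces, exactness or separability. In particular, every unital simple $\mathcal Z$-stable \CA\ has exponential rank at most $1+\ep$.

Neither hypothesis can be removed. The conclusion fails for a non-simple algebra of stable rank one, and for a unital simple AH-algebra of stable rank two. We also construct a unital simple AH-algebra of infinite exponential rank.
\end{abstract}

\section{Introduction}

By the spectral theorem, every unitary matrix has a selfadjoint logarithm. In a general unital \CA\ $A$, an element of the identity component $U_0(A)$ of the unitary group is only a finite product of exponentials. When single exponentials are dense in $U_0(A)$, one says that $A$ has exponential rank at most $1+\ep$. Lin \cite{L93} proved this for all algebras of real rank zero. In the other direction, Phillips \cite{Ph3} showed that the exponential rank of $C(X,M_n)$ can be arbitrarily large.

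For simple algebras which need not have real rank zero, the bound $1+\ep$ has been obtained for a succession of regular classes. Phillips \cite{Ph2} treated simple limits of sums of algebras $C(X,M_n)$ with bounded dimension. Lin treated unital simple algebras of tracial rank at most one \cite{L09}, and then unital separable simple $\mathcal Z$-stable algebras of rational tracial rank at most one \cite{L14}. Recently Elliott, Li and Niu \cite{ELN} treated a large class of reduced free products, using their classification of embeddings into exact monotracial algebras with stable rank one and strict comparison. In the last three papers one builds an exponential with (nearly) the tracial distribution and the determinant of the given unitary, and then applies a uniqueness theorem. These uniqueness theorems, like the one in \cite{CGSTW}, concern algebras with strict comparison.

All the algebras in the preceding paragraph have stable rank one. We show that this alone is enough: if $A$ is simple and has stable rank one, then
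$$
U_0(\tA)=\overline{\{\exp(ih): h\in \tA_{s.a.}\}}
$$
(Theorem \ref{main}). The bound $1+\ep$ follows for all unital simple $\mathcal Z$-stable algebras and for all unital separable simple pure algebras. It also follows for many algebras without strict comparison, such as Villadsen algebras of the first type (Corollary \ref{cor}). The $\ep$ cannot be dropped, since the free products of \cite{ELN} contain unitaries in $U_0$ which are not exponentials.

The proof uses neither traces nor determinants. We work in the sequence algebra $B$ of $\tA$, with an ideal $J$ of sequences which are small in the Cuntz semigroup. It is a variant of the ideal of Cuntz-null sequences in \cite{FLL}. The first step is that $B/J$ has real rank zero. Fu \cite{Fu} proved the corresponding statement for the trace-kernel ideal, but tracial smallness is not sufficient here. Our argument is a block form of the classical tridiagonalization of a Hermitian matrix. Lin's theorem for real rank zero then gives an approximate logarithm of $u$ modulo $J$, which we adjust so as to remove an obstruction in $K_1(J)$. The remaining error is absorbed by a stable uniqueness argument in the spirit of \cite{DE}, which we carry out directly with Berg's technique \cite{Be}. Dividing a problem between an ideal of a sequence algebra and its quotient is the strategy of \cite{CGSTW}.

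It is then natural to ask whether every unital simple \CA\ has exponential rank at most $1+\ep$. The answer is no. It fails already in stable rank two (Theorem \ref{sr2}), and the exponential rank of a unital simple AH-algebra can be infinite (Theorem \ref{infinite}). These examples combine Villadsen's second construction \cite{V} with topological obstructions, in the spirit of \cite{Ph3}, which survive on the zero set of a section of a vector bundle. Finally, Proposition \ref{nonsimple} shows that simplicity is needed.

\section{Preliminaries}

\begin{df}
Put $\tA=A$ if $A$ is unital, and let $\tA$ be the unitization otherwise. We write $\cer(A)\le r+\ep$ if products of $r$ exponentials $\exp(ih)$, $h\in\tA_{s.a.}$, are dense in $U_0(\tA)$. We write $\cer(A)=\infty$ if this holds for no $r$.

If $J$ is a closed ideal of a unital \CA\ $B$, let $G(J)$ be the path component of $1$ in the group of unitaries belonging to $1+J$. It is a normal subgroup of $U(B)$.
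\end{df}

\begin{NN}\label{cuntz}
For positive $a,b$ in matrix algebras over $A$, we write $a\lesssim b$, or $[a]\le[b]$, for Cuntz subequivalence. The hereditary subalgebra generated by $b$ is $\Her(b)$. We use the elementary properties of this relation freely (see \cite{R92}), in particular the following.

(i) If $a\lesssim b$ and $\dt>0$, then $(a-\dt)_+=x^*x$ for some $x$ with $xx^*\in\Her(b)$.

(ii) If $a$ is selfadjoint, $b,c\ge0$ and $a\le b+c$, then $[a_+]\le[b]+[c]$. In particular, $\|a-b\|<\dt$ implies $(a-\dt)_+\lesssim b$.

(iii) Let $A$ be simple. Finitely many non-zero elements of $A_+$ have a common non-zero lower bound for $\lesssim$. If $b,d\in A_+$, $d\ne0$ and $\dt>0$, then $[(b-\dt)_+]\le n[d]$ for some $n$.
\end{NN}

Recall that $A$ has stable rank one if the invertible elements are dense in $\tA$. It has real rank zero if the invertible selfadjoint elements are dense in $\tA_{s.a.}$. We need the following known results.

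\begin{thm}\label{srfacts}
Let $A$ have stable rank one.

{\rm (1)} Matrix algebras over $A$ and hereditary subalgebras of $A$ have stable rank one {\rm (\cite{Ri1}, \cite{BP})}.

{\rm (2)} The map $U(\tA)/U_0(\tA)\to K_1(\tA)$ is injective {\rm (\cite{Ri2})}.

{\rm (3)} If $[a]+[c]\le[b]+[(c-\dt)_+]$ for some $\dt>0$, then $[a]\le[b]$ {\rm (Theorem 4.3 of \cite{RW})}.
\end{thm}

\begin{thm}\label{rrfacts}
Let $Q$ be a unital \CA\ of real rank zero.

{\rm (1)} Unitaries with finite spectrum are dense in $U_0(Q)$ {\rm (\cite{L93})}.

{\rm (2)} If $q,p_1,\dots,p_n$ are projections in matrix algebras over $Q$ and $q\lesssim p_1\oplus\dots\oplus p_n$, then $q$ is equivalent to $q_1\oplus\dots\oplus q_n$ for some projections $q_j\le p_j$ {\rm (\cite{Zh})}.
\end{thm}

\section{Small spectral subspaces and real rank zero}

\begin{lem}\label{tri}
Let $C$ be a unital \CA\ of stable rank one and let $r$ be the first row of an invertible matrix $T\in M_n(C)$. Then the set of $a\in M_n(C)_{s.a.}$ for which $a^2+r^*r$ is invertible is dense in $M_n(C)_{s.a.}$.
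\end{lem}

\begin{proof}
Represent $C$ faithfully and unitally. Then $a^2+r^*r$ is invertible exactly when the operator $\xi\mapsto(a\xi,r\xi)$ is bounded below. This property is preserved when $(a,r)$ is replaced by $(T^*aT,rT)$. So for each $n$ it suffices to treat $r=(1,0,\dots,0)$.

We use induction on $n$, the case $n=1$ being trivial. For $n>1$ write
$$
a=\begin{pmatrix}\alpha&v\\ v^*&a_1\end{pmatrix},\qquad a_1\in M_{n-1}(C).
$$
Invertible elements are dense in $M_{n-1}(C)$. So after a small perturbation, $v$ is the first row of an invertible matrix. By induction, after a small perturbation of $a_1$, the operator $\xi'\mapsto(a_1\xi',v\xi')$ is bounded below. Now consider a sequence of vectors $\xi=(\xi_1,\xi')$ with $a\xi\to0$ and $\xi_1\to0$. Then $v\xi'\to0$ and $a_1\xi'\to0$, so $\xi\to0$. This is the required property.
\end{proof}

\begin{lem}\label{small}
Let $A$ be a simple \CA\ of stable rank one, $d\in A_+\setminus\{0\}$, $a\in\tA_{s.a.}$ and $\ep>0$. Then there are $a'\in\tA_{s.a.}$ and $\eta>0$ such that
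$$
\|a-a'\|<\ep\quad\text{and}\quad(\eta-|a'|)_+\lesssim d .
$$
\end{lem}

\begin{proof}
After a small perturbation and possibly a change of sign, $a\in t+A$ for a scalar $t>0$. (If $A$ is unital, take $t=1$.) Write $a=t+c-b$ with $b,c\in A_+$ and $bc=0$. Put $D=\Her(d)$. By \ref{cuntz}(i) and (iii), after replacing $b$ by $(b-\dt)_+$ for a small $\dt$, we may assume that $b=x^*x$ for a column $x\in M_{n,1}(A)$ with $xx^*\in M_n(D)$.

The algebra $C=D+\C1$ has stable rank one. Apply Lemma \ref{tri} to $t-xx^*\in M_n(C)$. We obtain a positive invertible $m\in M_n(C)$, as close to $t1$ as we wish, such that $g^2+e_{11}$ is invertible, where $g=m-xx^*$. Choose $\kappa>0$ with $\kappa m\le g^2+e_{11}$, and put
$$
y=m^{-1}x,\qquad z=e_{11}y,\qquad a_0=1-x^*m^{-1}x .
$$
Then $gy=xa_0$. Hence
$$
\kappa(1-a_0)=\kappa\,y^*my\le y^*(g^2+e_{11})y\le\|x\|^2a_0^2+z^*z .
$$
The function $s\mapsto\kappa(1-s)-\|x\|^2s^2$ is positive near $0$. So by \ref{cuntz}(ii), $(\eta-t|a_0|)_+\lesssim z^*z$ for some $0<\eta<t$. Since $zz^*\in e_{11}M_n(D)e_{11}$, we also have $z^*z\lesssim d$.

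Put $a'=c+ta_0$. If $m$ is close enough to $t1$, then $\|a-a'\|<\ep$. Finally, $c$ is positive and orthogonal to $1-a_0$, and $\eta<t$. Therefore $(\eta-|a'|)_+=(\eta-t|a_0|)_+\lesssim d$.
\end{proof}

\begin{df}\label{defJ}
Let $(d_n)$ be a sequence in $A_+\setminus\{0\}$. Put $B=\ell^\infty(\tA)/c_0(\tA)$, and identify $\tA$ with the constant sequences. Consider the elements of $B$ which have a representative $(x_n)$ such that, for some integer $K$,
$$
[x_n^*x_n]\le K[d_n]\quad\text{for all }n .
$$
They form a selfadjoint two-sided ideal. Let $J$ be its closure and let $\Pi:B\to B/J$ be the quotient map.

Suppose that $c\in J_+$ is represented by a positive sequence $(c_n)$, and let $\dt>0$. By \ref{cuntz}(ii) there is $K$ such that
\begin{equation}\label{Jsmall}
[(c_n-\dt)_+]\le K[d_n]\quad\text{for all large }n .
\end{equation}
\end{df}

\begin{thm}\label{rr0}
Let $A$ be simple and of stable rank one. Then $B$ has stable rank one and $B/J$ has real rank zero.
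\end{thm}

\begin{proof}
Every $x\in B$ is represented by a sequence of invertible elements. Taking polar decompositions gives $x=w|x|$ with $w$ unitary. So $x$ is the limit of the invertible elements $w(|x|+\dt)$.

Let $a\in B_{s.a.}$ be represented by a selfadjoint sequence $(a_n)$, and let $\ep>0$. By Lemma \ref{small} there are $a_n'$ and $\eta_n>0$ with $\|a_n-a_n'\|<\ep$ and $(\eta_n-|a_n'|)_+\lesssim d_n$. Put
$$
g_n(s)=s+\ep\max\{-1,\min\{1,s/\eta_n\}\},\qquad a_n''=g_n(a_n').
$$
Since $|g_n(s)|\ge\ep$ for $|s|\ge\eta_n$, we have $(\ep-|a_n''|)_+\lesssim d_n$. So the class $a''$ of $(a''_n)$ satisfies $(\ep-|a''|)_+\in J$. Thus $\Pi(a'')$ is invertible, and $\|a-a''\|\le2\ep$.
\end{proof}

\section{Approximate unitary equivalence and exponentials}

Let $S$ be the bilateral shift $S\xi_j=\xi_{j+1}$ on the standard basis of $\ell^2(\Z)$. Let $S_k\in M_k$ be the cyclic shift. The first lemma is an instance of Berg's technique \cite{Be}.

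\begin{lem}\label{berg}
For every $\ep>0$ there are $m\ge1$ and a unitary $T:\C\oplus\ell^2(\Z)\to\ell^2(\Z)$ such that
$$
T\xi_j=\xi_j\ \ (j\le0),\qquad T\xi_j=\xi_{j+1}\ \ (j\ge m),\qquad \|T(1\oplus S)T^*-S\|<\ep .
$$
\end{lem}

\begin{proof}
Fix $k\ge1$ and let $p_j$ be the projection onto $\C(\xi_j-\xi_{j+k})$. Then $p_1,\dots,p_k$ are mutually orthogonal and $Sp_jS^*=p_{j+1}$. The unitary $F=\exp(i\pi p_0)$ interchanges $\xi_0$ and $\xi_k$. So $SF$ is the direct sum of a cyclic shift on $\xi_1,\dots,\xi_k$ and a bilateral shift on the other basis vectors. For $g=\exp\big(-i\pi\sum_{j=1}^k(1-j/k)p_j\big)$ we compute
$$
g(SF)g^*S^*=g\exp(i\pi p_1)Sg^*S^*=\exp\Big(\frac{i\pi}{k}\sum_{j=1}^kp_j\Big).
$$
Composing $g^*$ with a relabelling of the basis, we obtain a unitary $T_k:\ell^2(\Z)\to\C^k\oplus\ell^2(\Z)$ with
$$
T_k\xi_j=\xi_j\ \ (j\le0),\qquad T_k\xi_j=\xi_{j-k}\ \ (j>2k),\qquad\|T_kST_k^*-S_k\oplus S\|\le\pi/k .
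$$
Comparing eigenvalues gives a unitary $V\in M_{k+1}$ with $\|V(1\oplus S_k)V^*-S_{k+1}\|\le2\pi/k$. Take $k>4\pi/\ep$, $m=2k+2$ and $T=T_{k+1}^*(V\oplus1)(1\oplus T_k)$.
\end{proof}

\begin{lem}\label{stable}
Let $J$ be a closed ideal of a unital \CA\ $B$. Let $u\in U(B)$, $y\in G(J)$ and $\ep>0$. Then there are distinct $\lambda_1,\dots,\lambda_N\in\T$ and a unitary $W\in1+M_{N+1}(J)$ such that, with $U=\diag(u,\lambda_1,\dots,\lambda_N)$,
\begin{equation}\label{stab}
\|W(y\oplus1_N)UW^*U^*-1\|<\ep .
\end{equation}
\end{lem}

\begin{proof}
Represent $B$ faithfully and unitally on $H$. Regard operators on $H\otimes\ell^2(\Z)$ and on $H\otimes(\C\oplus\ell^2(\Z))$ as matrices. Call a unitary $X$ on either space \emph{finitary} if $X-1$ has finitely many non-zero entries, all in $J$. For a sequence $b=(b_j)_{j\in\Z}$ in $U(B)$, put $S_b=S\diag(b_j)$. Write $S_u$ when $b_j=u$ for all $j$. Put $\dt=\ep/4$.

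\emph{Step 1.} Suppose that $b_j\in G(J)u$ for all $j$, and that $b_j=u$ for $|j|\ge M$. We claim that there is a finitary $g=\diag(g_j)$ with $\|gS_bg^*-S_u\|<\dt$.

The weights of $gS_bg^*$ are $g_{j+1}b_jg_j^*$. Put $g_j=1$ for $j\le-M$, and $g_{j+1}=ug_jb_j^*$ for $-M\le j<M$. Then the weights with $j<M$ equal $u$. These $g_j$ lie in $G(J)$, since $G(J)$ is normal. Choose $z_0=g_M,z_1,z_2,\dots$ in $G(J)$, eventually equal to $1$, with $\|z_{l+1}-z_l\|<\dt$. Put $g_{M+l}=u^lz_lu^{-l}$. The weight at $M+l$ is $u^{l+1}z_{l+1}z_l^*u^{-l}$, which is within $\dt$ of $u$. This proves the claim.

\emph{Step 2.} Let $m$ and $T$ be given by Lemma \ref{berg} for $\dt$, and put $v=yu$. Let $b_j=v$ for $1\le j<m$ and $b_j=u$ otherwise. Let $b'_j=v$ for $1\le j\le m$ and $b'_j=u$ otherwise. The unitary $T$ maps $\C\oplus{\rm span}\{\xi_1,\dots,\xi_{m-1}\}$ onto ${\rm span}\{\xi_1,\dots,\xi_m\}$. Hence $T(v\oplus\diag(b_j))T^*=\diag(b_j')$, and therefore
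$$
\|T(v\oplus S_b)T^*-S_{b'}\|<\dt,\qquad\|T(u\oplus S_u)T^*-S_u\|<\dt .
$$
Let $g$ and $g'$ be given by Step 1 for $b$ and $b'$. Then $W_0=T^*g'T(1\oplus g^*)$ is finitary, and
$$
\|W_0(v\oplus S_u)W_0^*-u\oplus S_u\|<4\dt=\ep .
$$
Conjugation by $1\oplus\diag(u^{-j})$ preserves finitary unitaries and carries $S_u$ to $S$. So there is a finitary $W$ which satisfies (\ref{stab}) with $u\oplus S$ in place of $U$ and $y\oplus1$ in place of $y\oplus1_N$.

\emph{Step 3.} Choose $M$ such that $W-1$ involves only the summand $\C$ and the vectors $\xi_j$ with $|j|<M$. Then $UW^*U^*$ is unchanged when $S$ is replaced by the cyclic shift of $\xi_{-M},\dots,\xi_M$. This cyclic shift has $N=2M+1$ distinct eigenvalues. Diagonalizing it completes the proof.
\end{proof}

\begin{NN}\label{setting}
In the next two statements, $A$ is simple and of stable rank one, and $u\in U(\tA)$ satisfies $u-1\in A$ and ${\rm sp}(u)=\T$.

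The $n$-th roots of unity divide $\T$ into $n$ open arcs. Choose $f_{n,j}\in C(\T)_+$ which is non-zero exactly on the $j$-th arc. Each $f_{n,j}(u)$ is a non-zero element of $A$. By \ref{cuntz}(iii) there is $d_n\in A_+\setminus\{0\}$ with $d_n\lesssim f_{n,j}(u)$ for $j=1,\dots,n$. Let $B$ and $J$ be as in \ref{defJ} for this sequence.

A fixed open arc contains any given number of the $n$ arcs once $n$ is large. So for all $\lambda\in\T$, $\dt>0$ and $K\ge1$,
\begin{equation}\label{dsmall}
K[d_n]\le[(\dt-|u-\lambda|^2)_+]\quad\text{for all large }n .
\end{equation}
\end{NN}

\begin{lem}\label{room}
For every $c\in J_+$ and $\lambda\in\T$ there is a contraction $s\in B$ with
$$
us=\lambda s,\qquad cs=0,\qquad s^*sc=c .
$$
\end{lem}

\begin{proof}
Represent $c$ by a positive sequence $(c_n)$ and fix $\dt>0$. Put
$$
a_n=|u-\lambda|^2+(c_n-2\dt)_+,\qquad x_n=(\dt-a_n)_+ .
$$
Then $\dt-|u-\lambda|^2\le x_n+(c_n-2\dt)_+$. By (\ref{Jsmall}), (\ref{dsmall}) and \ref{cuntz}(ii), for all large $n$,
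$$
2[(c_n-\dt)_+]\le[(\dt-|u-\lambda|^2)_+]\le[x_n]+[(c_n-2\dt)_+].
$$
By \ref{srfacts}(3), $(c_n-\dt)_+\lesssim x_n$. So there is $r_n$ with $r_n^*r_n=(c_n-2\dt)_+$ and $r_nr_n^*\in\Her(x_n)$.

Put $s_n=r_n\max\{r_n^*r_n,\dt\}^{-1/2}$. This is a contraction, and $\|(1-s_n^*s_n)c_n\|\le3\dt$. Since $s_ns_n^*\in\Her(x_n)$, we have $s_n^*a_ns_n\le\dt$. Therefore
$$
\|(u-\lambda)s_n\|^2\le\dt\quad\text{and}\quad\|c_n^{1/2}s_n\|^2\le3\dt .
$$
Now let $\dt$ tend to $0$ sufficiently slowly as $n\to\infty$, and let $s$ be the class of $(s_n)$.
\end{proof}

In particular $1\notin J$. We can now prove the uniqueness theorem that we need.

\begin{thm}\label{unique}
For every $y\in G(J)$ and $\ep>0$ there is a unitary $V\in B$ such that
$$
\|VyuV^*-u\|<\ep .
$$
\end{thm}

\begin{proof}
Take $W$ and $U=\diag(u,\lambda_1,\dots,\lambda_N)$ from Lemma \ref{stable}. Put $Y=y\oplus1_N$ and $W'=UW^*U^*$. Let $c\in J_+$ be the sum of $x^*x+xx^*$ over all entries $x$ of $W-1$, $Y-1$ and $W'-1$. These entries lie in $D=\overline{cBc}$.

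Let $s_j$ be given by Lemma \ref{room} for $c$ and $\lambda_j$. Since $s_j^*s_k=(us_j)^*(us_k)=\overline{\lambda_j}\lambda_ks_j^*s_k$, we have $s_j^*s_k=0$ for $j\ne k$. Moreover $Ds_j=0$, and $s_j^*s_j$ acts as a unit on $D$. Hence the row $R=(1,s_1,\dots,s_N)$ satisfies
$$
uR=RU\quad\text{and}\quad XR^*RX'=XX'\quad\text{for all }X,X'\in M_{N+1}(D).
$$
So $\Phi(\mu1+X)=\mu1+RXR^*$ defines a unital $*$-homomorphism from $\C1+M_{N+1}(D)$ to $B$. We have $\Phi(Y)=y$ and $u\Phi(W^*)u^*=\Phi(W')$. For $V=\Phi(W)$ it follows that
$$
\|VyuV^*u^*-1\|=\|\Phi(WYW'-1)\|<\ep .\qedhere
$$
\end{proof}

The next lemma is the matching existence statement.

\begin{lem}\label{exist}
Let $B$ be a unital \CA\ of stable rank one, and let $J$ be a proper closed ideal such that $B/J$ has real rank zero. For every $u\in U_0(B)$ and $\ep>0$ there are $y\in G(J)$ and $h\in B_{s.a.}$ such that
$$
\|yu-\exp(2\pi ih)\|<\ep .
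$$
\end{lem}

\begin{proof}
Let $\Pi$ be the quotient map. By \ref{rrfacts}(1) there is $a\in(B/J)_{s.a.}$ with $\|a\|<\ep$ such that $\exp(ia)\Pi(u)$ has finite spectrum. Lifting $a$, we obtain $u'\in U_0(B)$ with $\|u-u'\|<\ep$ and
$$
\Pi(u')=\exp(2\pi ik),\qquad k=\sum_j\theta_je_j .
$$
Here the $\theta_j$ are real and the $e_j$ are finitely many projections with sum $1$. Let $h_0$ be a selfadjoint lift of $k$, and put $y_0=\exp(2\pi ih_0)(u')^*$. Then $y_0\in(1+J)\cap U_0(B)$. By exactness, $-[y_0]=\partial x$ in $K_1(J)$ for some $x\in K_0(B/J)$, where $\partial$ is the exponential map.

By \ref{rrfacts}(2), $x$ is an integer combination of the classes of finitely many projections $q_1,\dots,q_r$ in $B/J$ itself. By \ref{rrfacts}(2) again, $q_1$ is equivalent to a sum of subprojections of the $e_j$. Split each $e_j$ accordingly into two projections. Repeat this with $q_2$ and the new partition of $1$, and so on. We obtain mutually orthogonal projections $p_l$, each dominated by some $e_j$, and integers $m_l$ with $x=\sum_lm_l[p_l]$.

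Let $h_l$ be a selfadjoint lift of $p_l$, and put $h=h_0+\sum_lm_lh_l$. Since $k$ and the $p_l$ commute, the path
$$
t\mapsto\exp\Big(2\pi i\big(h_0+t\sum_lm_lh_l\big)\Big)\exp(-2\pi ih_0)\prod_l\exp(-2\pi itm_lh_l),\qquad t\in[0,1],
$$
lies in $1+J$. It starts at $1$, and $\partial[p_l]=[\exp(2\pi ih_l)]$. So $\exp(2\pi ih)\exp(-2\pi ih_0)$ lies in $1+J$ and has class $\partial x=-[y_0]$.

Thus $y=\exp(2\pi ih)(u')^*$ lies in $1+J$ and has class $0$ in $K_1(J)$. By \ref{srfacts}(1) and (2), $y\in U_0(J+\C1)$. Dividing a path from $1$ to $y$ by its scalar part shows that $y\in G(J)$. Since $yu'=\exp(2\pi ih)$, the lemma follows.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a simple \CA\ of stable rank one. For every $u\in U_0(\tA)$ and $\ep>0$ there is $h\in\tA_{s.a.}$ such that
$$
\|u-\exp(ih)\|<\ep .
$$
\end{thm}

\begin{proof}
Multiplying by a scalar, we may assume that $u-1\in A$. If ${\rm sp}(u)\ne\T$, then $u$ is an exponential. Otherwise let $B$ and $J$ be as in \ref{setting}. By Theorem \ref{rr0} and Lemma \ref{exist}, there are $y\in G(J)$ and $k\in B_{s.a.}$ with $\|yu-\exp(ik)\|<\ep/2$. By Theorem \ref{unique}, there is a unitary $V\in B$ with $\|VyuV^*-u\|<\ep/2$. Hence
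$$
\|u-\exp(iVkV^*)\|<\ep .
$$
Represent $VkV^*$ by a selfadjoint sequence $(h_n)$, and take $h=h_n$ for a large $n$.
\end{proof}

\begin{cor}\label{cor}
A unital simple \CA\ $A$ satisfies $\cer(A)\le1+\ep$ in each of the following cases:

{\rm (1)} $A$ is $\mathcal Z$-stable;

{\rm (2)} $A$ is separable and pure, that is, its Cuntz semigroup is almost unperforated and almost divisible;

{\rm (3)} $A$ is an AH-algebra with diagonal connecting maps, for example a Villadsen algebra of the first type;

{\rm (4)} $A=C(X)\rtimes\Z^d$ for a free minimal action on a compact metric space.
\end{cor}

\begin{proof}
In cases (1) and (2), $A$ either has stable rank one or is purely infinite (\cite{GJS}, \cite{R04}, \cite{L23}). For purely infinite simple algebras the conclusion is due to Phillips \cite{Ph1}. In cases (3) and (4), $A$ has stable rank one by \cite{EHT} and \cite{LN} respectively.
\end{proof}

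\section{Unitaries which are not limits of exponentials}

We now show that the hypotheses of Theorem \ref{main} are needed. We begin with two obstructions on manifolds.

\begin{NN}\label{loop}
Identify $SU(2)$ with the unit quaternions, and $S^2$ with the purely imaginary ones. For $d\ge1$ put $Y=(S^2)^d$ and $\Omega_d=Y\times[0,d]$. Let $\theta$ be a smooth increasing homeomorphism of $[0,d]$ which fixes the integers and has all derivatives zero there. Define a smooth map $u_d:\Omega_d\to SU(2)$ by
$$
u_d(y_1,\dots,y_d,t)=\exp(\pi\theta(t)y_j)\quad\text{for }j-1\le t\le j .
$$
It equals $(-1)^t$ at integers $t$. In particular it is $1$ on $Y\times\{0\}$, so $u_d\in U_0(C(\Omega_d,M_2))$.

By a \emph{degree one map onto} $\Omega_d$ we mean a smooth map $f:(Z,\partial Z)\to(\Omega_d,\partial\Omega_d)$ of total degree one. Here $Z$ is a compact oriented manifold of dimension $2d+1$, not necessarily connected.
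\end{NN}

\begin{lem}\label{obs1}
Let $w\in U(N-2)$, let $d>rN^2$, and let $f:Z\to\Omega_d$ be a degree one map. Then there are no smooth maps $h_1,\dots,h_r:Z\to(M_N)_{s.a.}$ with $(u_d\circ f)\oplus w=\prod_k\exp(ih_k)$.
\end{lem}

\begin{proof}
Let $\omega={\rm Tr}((g^{-1}{\rm d}g)^3)$, a closed $3$-form on $U(N)$. Its restriction to $SU(2)\oplus w$ is a non-zero multiple of the volume form. Put $\alpha=(u_d\oplus w)^*\omega$. Integrating $\alpha$ in the last variable from $0$ to $t$ gives a $2$-form $\gamma$ on $\Omega_d$ with ${\rm d}\gamma=\alpha$. It restricts to $0$ on $Y\times\{0\}$, and to $\sigma=\sigma_1+\dots+\sigma_d$ on $Y\times\{d\}$. Here $\sigma_j$ is a $2$-form on the $j$-th sphere. Its integral is non-zero, because $u_d$ covers $SU(2)$ once as $(y_j,t)$ runs through $S^2\times[j-1,j]$. Thus $\sigma$ is closed and $\int_Y\sigma^d\ne0$. We also write $\sigma$ for its pull-back to $Z$.

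Let $F:((M_N)_{s.a.})^r\to U(N)$ be the product of the exponentials. Its domain is a real vector space of dimension $rN^2$. So $F^*\omega={\rm d}\beta$ for a $2$-form $\beta$, and $\beta^D=0$ for $D=\lfloor rN^2/2\rfloor+1$.

Suppose that $H=(h_1,\dots,h_r)$ exists. Then $\zeta=H^*\beta-f^*\gamma$ is closed. Write $\partial Z=Z_0\sqcup Z_1$, where $Z_0$ lies over $t=0$ and $Z_1$ over $t=d$. Then $\zeta^D=0$ on $Z_0$, and $(\zeta+\sigma)^D=0$ on $Z_1$. Since $d\ge2D-1$, the binomial expansion of $((\zeta+\sigma)-\zeta)^d$ gives
$$
\sigma^d=\zeta^DP+(\zeta+\sigma)^DQ
$$
for polynomials $P$ and $Q$ in $\zeta$ and $\sigma$. By Stokes' theorem,
$$
\int_{Z_1}\sigma^d=\int_{Z_1}\zeta^DP=\int_{\partial Z}\zeta^DP=0 .
$$
But $Z_1\to Y$ has degree $\pm1$, a contradiction.
\end{proof}

\begin{lem}\label{obs2}
There is $\ep_1>0$ such that, for every degree one map $f:Z\to\Omega_3$, no continuous $v:Z\to U(2)$ satisfies $\|v^2-u_3\circ f\|<\ep_1$.
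\end{lem}

\begin{proof}
Suppose that $v$ exists. Below, ``close'' means within an absolute constant times $\ep_1$. Replace $Z$ by a component of odd degree, and write $f=(y_1,y_2,y_3,t)$.

Now $\det v$ is everywhere close to $1$ or everywhere close to $-1$. Divide $v$ by a continuous square root of $\det v$. We get $q:Z\to SU(2)$ with $q^2$ close to $u_3\circ f$ in the first case, and close to $-u_3\circ f$ in the second. Put $j=1$ in the first case and $j=2$ in the second. In both cases, where $|t-j|\le1$, the map $q^2$ is close to
$$
-\exp(\pi(\theta(t)-j)y),
$$
with $y=y_j$ for $t\le j$ and $y=y_{j+1}$ for $t\ge j$.

Choose regular values $t_-<j<t_+$ of $t$ with $1/3<|\theta(t_\pm)-j|<2/3$. Let $Z'$ be the compact manifold on which $t_-\le t\le t_+$, with boundary $Z_-\sqcup Z_+$. For small $\ep_1$ we have $q^2\ne1$ on $Z'$. So $a={\rm Im}\,q/|{\rm Im}\,q|$ is a continuous map from $Z'$ to $S^2$. Since ${\rm Im}(q^2)=2\,{\rm Re}(q)\,{\rm Im}(q)$, the map $a$ is close to $\pm y_j$ on $Z_-$ and close to $\pm y_{j+1}$ on $Z_+$. The signs are locally constant.

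Consider the map $Z'\to(S^2)^3$ obtained from $(y_1,y_2,y_3)$ by replacing $y_j$ with $a$. On $Z_-$ it has odd degree, since $f$ does. On $Z_+$ it is not surjective, so it has degree $0$. This contradicts the cobordism invariance of the degree modulo $2$.
\end{proof}

The next lemma lets us carry these obstructions through an inductive limit.

\begin{lem}\label{zero}
Let $P=\prod_j\CP^{M_j}$ be a finite product, and let $L_j$ be the hyperplane bundle of the $j$-th factor. Let $s$ be a continuous section of $E=\bigoplus_jL_j^{\oplus k_j}$ over $\Omega_d\times P$, where $k_j\le M_j$. For every $\dt>0$ there is a compact submanifold $Z\subset\Omega_d\times P$ on which $\|s\|<\dt$, and such that the projection $Z\to\Omega_d$ is a degree one map.
\end{lem}

\begin{proof}
Restricting to linear subspaces, we may assume that $k_j=M_j$. Approximate $s$ within $\dt$ by a smooth section which, together with its restriction to $\partial\Omega_d\times P$, is transverse to the zero section. Its zero set $Z$ is a compact oriented manifold of dimension $2d+1$, with boundary $Z\cap(\partial\Omega_d\times P)$. The degree of $Z\to\Omega_d$ is the signed number of zeros in a generic fibre $\{x\}\times P$. This is the Euler number $\int_P\prod_jc_1(L_j)^{M_j}=1$.
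\end{proof}

\begin{NN}\label{vill}
We use the following form of the construction in \cite{V}. Start with a non-zero Hermitian vector bundle $V_0$ over a compact connected metric space $X_0$, and with positive integers $M_1,M_2,\dots$. Put $X_j=X_{j-1}\times\CP^{M_j}$, and let $L_j$ be the hyperplane bundle of the new factor. Choose points $x_j\in X_j$ such that, for every $k$, the images in $X_k$ of the $x_j$ with $j\ge k$ are dense. Suppressing pull-backs, put
$$
V_j=V_{j-1}\oplus\big(V_{j-1}|_{x_{j-1}}\otimes L_j\big).
$$
Let $A_j$ be the algebra of continuous endomorphisms of $V_j$. Embed $A_{j-1}$ in $A_j$ by $a\mapsto a\oplus(a(x_{j-1})\otimes1)$.

A non-zero element of $A_k$ is nowhere zero, and hence full, in some later $A_j$. So $A=\varinjlim A_j$ is a unital simple AH-algebra.
\end{NN}

\begin{thm}\label{infinite}
There is a unital simple AH-algebra $A$ with $\cer(A)=\infty$.
\end{thm}

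\begin{proof}
In \ref{vill}, let $X_0$ be the Hilbert cube, let $V_0$ be trivial of rank $2$, and let $M_j=j4^j$. The summand added at stage $j$ is $L_j^{\oplus2^j}$.

Fix $r\ge1$. Put $N=2^{r+1}$ and choose $d>(r+1)N^2$. Embed $\Omega_d$ in $X_0$. Since $u_d$ is a product of exponentials, it extends to some $u\in U_0(A_0)$. Suppose that $u$ is a limit of products of $r$ exponentials in $A$. Then there are $l>r$ and $h_1,\dots,h_r\in(A_l)_{s.a.}$ with $\|u-\prod_k\exp(ih_k)\|<1/2$.

Restrict $X_0$ to $\Omega_d$, and each of $\CP^{M_1},\dots,\CP^{M_r}$ to a point. Then $V_l$ becomes
$$
\C^N\oplus\bigoplus_{r<j\le l}L_j^{\oplus2^j}.
$$
The unitary $u$ is block diagonal, and its block on $\C^N$ is $u_d\oplus w$ for a constant unitary $w$. The blocks of $h_1,\dots,h_r$ from $\C^N$ to its complement form a section of $\bigoplus_{r<j\le l}L_j^{\oplus rN2^j}$. Moreover $rN2^j\le M_j$ for $j>r$. By Lemma \ref{zero} there is a degree one map $f:Z\to\Omega_d$ such that these blocks have norm less than $1/(4r)$ on $Z$.

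Let $h_k'$ be a sufficiently close smooth selfadjoint approximation to the $\C^N$ corner of $h_k|_Z$. Then
$$
\Big\|(u_d\circ f)\oplus w-\prod_k\exp(ih_k')\Big\|<1 .
$$
So $(u_d\circ f)\oplus w$ is a product of $r+1$ smooth exponentials. This contradicts Lemma \ref{obs1}.
\end{proof}

\begin{thm}\label{sr2}
There are a unital simple AH-algebra $A$ of stable rank two and a unitary $u\in U_0(A)$ which is not a limit of squares of unitaries. In particular, $u$ is not a limit of exponentials.
\end{thm}

\begin{proof}
Put $n_0=1$, $n_j=2^{j-1}$ for $j\ge1$, and $M_j=6n_j$ for $j\ge0$. In \ref{vill}, take $X_0=\Omega_3\times\CP^{M_0}$ and $V_0=\C^2\oplus L_0^{\oplus6}$.

Then $V_l$ has rank $R=8\cdot2^l$, and $\dim X_l=7+12\cdot2^l\le2R+1$ for $l\ge1$. The non-injective linear maps $\C^R\to\C^{2R}$ have real codimension $2R+2$. By transversality, $A_l$ has stable rank at most two. Hence so does $A$ (\cite{Ri1}).

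Let $\Lambda=\diag(\lambda_1,\dots,\lambda_6)$ with distinct $\lambda_k\in\T$, and put $u=u_3\oplus\Lambda\in U_0(A_0)$. By induction on $l$, in suitable bases of the fibres $V_{j-1}|_{x_{j-1}}$, the image of $u$ in $A_l$ is
$$
u_3\oplus\lambda_11_E\oplus\dots\oplus\lambda_61_E\oplus w\quad\text{on}\quad V_l=\C^2\oplus E^{\oplus6}\oplus E'.
$$
Here $E=\bigoplus_{j=0}^lL_j^{\oplus n_j}$, $E'=\bigoplus_{j=1}^lL_j^{\oplus2n_j}$, and $w$ is a unitary on $E'$.

Suppose that $v\in A_l$ is unitary and $\|v^2-u\|<\ep$. In what follows, the constants in $O(\ep)$ depend only on $\Lambda$. Let $(v_0,s_1,\dots,s_6,s')$ be the first block column of $v$, and put $s=s_1+\dots+s_6$. Since $\|vu-uv\|<2\ep$, we have $\|s_ku_3-\lambda_ks_k\|<2\ep$. Choose polynomials $q_k$ with $q_k(\lambda_k)=1$ and $q_k(\lambda_j)=0$ for $j\ne k$. Then
\begin{equation}\label{lagr}
\|s_k-s\,q_k(u_3)\|=O(\ep),\qquad k=1,\dots,6 .
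\end{equation}

The pair $(s,s')$ is a section of ${\rm Hom}(\C^2,E\oplus E')$, which contains at most $6n_j=M_j$ copies of $L_j$. By Lemma \ref{zero} there is a degree one map $f:Z\to\Omega_3$ such that $s$ and $s'$ have norm less than $\ep$ on $Z$. By (\ref{lagr}), the whole column $(s_1,\dots,s_6,s')$ is $O(\ep)$ on $Z$. Therefore, on $Z$,
$$
\|v_0^*v_0-1\|=O(\ep)\quad\text{and}\quad\|v_0^2-u_3\circ f\|=O(\ep).
$$
If $\ep$ is below a threshold independent of $l$, the unitary part of $v_0$ contradicts Lemma \ref{obs2}.

Every unitary of $A$ is a limit of unitaries in the algebras $A_l$. So $u$ is not a limit of squares. By Theorem \ref{main}, the stable rank of $A$ is not one.
\end{proof}

\begin{prop}\label{nonsimple}
There are a unital \CA\ $A$ of stable rank one and a unitary $u\in U_0(A)$ which is not a limit of squares of unitaries.
\end{prop}

\begin{proof}
Let $A$ consist of the functions in $C([1,3],M_3)$ whose values at $1$, $2$ and $3$ have the forms $\diag(a,a,b)$, $\diag(b,a,a)$ and $\diag(a,b,a)$ respectively. An element of $A$ can be perturbed to be invertible at these three points. It can then be perturbed to be invertible everywhere, since the singular matrices have real codimension two. So $A$ has stable rank one.

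Define real functions $\theta_j$ by $\theta_1=0$, $\theta_{j+3}=\theta_j+1$ and
$$
\theta_{j+1}(t)-\theta_j(t)=\frac{|t-j|}{|t-1|+|t-2|+|t-3|},\qquad j=1,2,3 .
$$
Put $u=\diag(e^{2\pi i\theta_1},e^{2\pi i\theta_2},e^{2\pi i\theta_3})\in A$. Choose $h\in A_{s.a.}$ with $\exp(ih(j))=u(j)$ for $j=1,2,3$. Then $u\exp(-ih)$ consists of two loops in $U(3)$ based at $1$. By adding multiples of $2\pi$ to the entry $b$ of $h(2)$ and of $h(3)$, we can make both winding numbers zero. So $u\in U_0(A)$.

Suppose that $v\in U(A)$ and that $\|v^2-u\|$ is sufficiently small. The eigenvalues of $v(t)$ lie near the six points $\mu_j(t)=e^{\pi i\theta_j(t)}$, $1\le j\le6$. Where $t$ has distance at least $1/4$ from $\{1,2,3\}$, these points are uniformly separated. There the number $n_j$ of eigenvalues near $\mu_j$ is locally constant, and $n_j+n_{j+3}=1$.

Now let $j\in\{1,2,3\}$ and $|t-j|\le1/4$. Only the pairs $\{\mu_j,\mu_{j+1}\}$ and $\{-\mu_j,-\mu_{j+1}\}$ can come together. The number of eigenvalues near the first pair is constant on this interval, and it is $0$ or $2$ at $t=j$ by the form of $v(j)$. Hence $n_j=n_{j+1}$ on each side of $t=j$, and none of the $n_k$ changes across $t=2$. It follows that $n_1=n_2=n_3=n_4$, which contradicts $n_1+n_4=1$.
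\end{proof}

\end{document}
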